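\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\def\P{\mathbf P}\def\E{\mathbf E}\def\F{\mathcal F}\def\D{\mathbb D}
\def\T{\mathcal T}\def\S{\mathcal S}\def\L{\mathcal L}\def\d{\,\mathrm d}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Det}{Det}

\title[Derivative martingale and Liouville spectrum]{The derivative martingale and the spectrum of Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Liouville measure with parameter $\gamma\in(0,2)$ on a closed surface, and the limits $W$ and $D$ of its additive and derivative martingales. We show that the renormalized sum of the inverse eigenvalues of the Liouville Laplacian is an explicit functional built on $D/W$. On the sphere it is, up to constants, the quantum Mabuchi K-energy of Lacoin, Rhodes and Vargas. The identity comes from an expansion of the massive determinant with a square-root remainder. Hence the spectral zeta function continues to $\Re s>1/2$. The same method gives an almost sure Weyl law with a power saving. Finally, the spectral formula controls the left tail of the K-energy. This constructs Liouville gravity of fixed area, coupled to the Mabuchi action or to a free field of any mass, for all $\gamma\in(0,2)$ and in every genus.
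\end{abstract}

\keywords{Derivative martingale, Gaussian multiplicative chaos, Mabuchi K-energy, Weyl law.}

\maketitle

\section{Introduction: Models and Results}

\subsection{Liouville measure}
Let $(\Sigma,g)$ be a smooth closed surface, connected and oriented, of genus $\mathbf h\ge0$. It has distance $d$, area measure $v$ and Laplacian $\Delta\le0$. Let $(e_j)_{j\ge1}$ be an orthonormal basis of the functions of mean zero, with $-\Delta e_j=\ell_je_j$. The Green function and its regular part are
\[
G(x,y):=2\pi\sum_j\frac{e_j(x)e_j(y)}{\ell_j},\qquad m(x):=\lim_{y\to x}\big[G(x,y)+\ln d(x,y)\big].
\]
We reveal the Gaussian free field scale by scale, just as a branching random walk is revealed generation by generation. Take independent Brownian motions $(B^j)_{j\ge1}$ with filtration $(\F_t)$, put $T(t):=(e^{2t}-1)^{-1}$, and define
\[
X_t:=\sum_je_j\int_0^t\sqrt{q_j}\d B^j,\qquad q_j(t):=2\pi|T'(t)|e^{-\ell_jT(t)}.
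\]
The smooth field $X_t$ has covariance $K_t=2\pi\int_{T(t)}^\infty(p_u-1/v(\Sigma))\d u$, where $p_u$ is the heat kernel. It converges to the free field $X$, whose covariance is $G$.

Fix $\gamma\in(0,2)$ and set
\[
\alpha:=2-\frac{\gamma^2}2,\qquad \kappa:=\frac4{\gamma^2},\qquad V_t(x):=K_t(x,x)-m(x).
\]
Let $\rho_t:=\exp(\gamma X_t-\frac{\gamma^2}2V_t)$, $\mu_t:=\rho_tv$ and $\xi_t:=X_t-\gamma V_t$. The measures $\mu_t$ converge a.s. to the \emph{Liouville measure} $\mu$. The additive and derivative martingales are
\[
W_t:=\mu_t(\Sigma),\qquad D_t:=\partial_\gamma W_t=\int\xi_t\d\mu_t .
\]
They converge a.s. and in $L^p$, $p<\kappa$, to limits $W$ and $D$ (for $D_t$, see Lemma \ref{tempered}). For a finite measure $\nu\ne0$ of total mass $|\nu|$, write $\hat\nu:=\nu/|\nu|$ and $I(\nu):=\iint G\d\hat\nu\d\hat\nu\ge0$.

For branching random walks, Chen, de Raph\'elis and Ma \cite{CRM} proved that the analogue of $D$ has a right tail of order $(\ln x/x)^\kappa$, and they described the walk conditioned on large $W$. The left tail on the binary tree was studied in \cite{BV,CHM}. For derivatives of the chaos in the continuum, see also \cite{Jego}. The tail questions come from Lacoin, Rhodes and Vargas \cite{LRV}, who used $D$ to define a \emph{quantum Mabuchi K-energy}. In our notation, and for the surface rescaled to unit area, it is
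\begin{equation}\label{Mabuchi}
\S:=\frac{2}{1-\gamma^2/4}\Big(\frac{\gamma D}{W}-\ln W\Big)-4(1-\mathbf h)I(\mu)+\frac1\pi\iint G(x,y)\,\mathrm{Scal}_g(y)\,v(\mathrm dy)\hat\mu(\mathrm dx).
\end{equation}
This functional is meant to describe gravity coupled to massive matter. For a smooth metric the link is known: the K-energy appears in the regularized trace of $(-\Delta)^{-1}$, which is the first-order term of the massive determinant. See Morpurgo \cite{Mor} and Ferrari, Klevtsov and Zelditch \cite{FKZ}. For the random metric, \eqref{Mabuchi} was not derived from matter. Its factor $(1-\gamma^2/4)^{-1}$ was chosen in \cite{LRV} to produce the right Weyl anomaly. Moreover, $e^{-\beta\S}$ was shown there to be integrable only for $\gamma<1$ and $\mathbf h\ge2$. The range $\gamma\in[1,2)$, the sphere and the torus were left open.

We derive the functional from the spectrum, and then use the spectrum to prove integrability. The central quantity is
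\begin{equation}\label{defT}
\T:=\frac1\alpha\Big(\frac{\gamma D}W-\ln W\Big)+\int m\d\hat\mu-I(\mu).
\end{equation}
Comparing with \eqref{Mabuchi}, we see that
\begin{equation}\label{ST}
\S=4\T+4\mathbf h\,I(\mu)+\int\chi_g\d\hat\mu
\end{equation}
for a deterministic smooth function $\chi_g$. On the round sphere, $\S=4\T+\text{const}$. In higher genus, extra terms of this kind are already present for smooth metrics \cite{FKZ}.

\subsection{The spectrum}
Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the form $\frac1{2\pi}\int|\nabla f|^2\d v$ on $L^2(\hat\mu)$. This is the spectrum of Liouville Brownian motion \cite{GRV16} on the surface of unit area. Since $\sum_{n\ge1}\lambda_n^{-2}<\infty$, we may define
\[
F(\Lambda):=\sum_{n\ge1}\Big[\frac\Lambda{\lambda_n}-\ln\Big(1+\frac\Lambda{\lambda_n}\Big)\Big],\qquad \mathcal N(\Lambda):=\#\{n\ge1:\lambda_n\le\Lambda\}.
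\]
On planar domains, Berestycki and Wong \cite{BW} proved a Weyl law. In our normalization it reads $\mathcal N(\Lambda)/\Lambda\to1/\alpha$ in probability, with no rate. The survey \cite{Ber} announces a second-order result for the heat trace in that setting. Our first theorem gives the next term of $F$ and bounds the remainder.

\begin{thm}\label{main}
There is a constant $b$, depending only on $\gamma$, such that
\[
\Err(\Lambda):=F(\Lambda)-\frac{\Lambda\ln\Lambda-\Lambda}{\alpha}-(\T-b)\Lambda
\]
has the following property. For all $\varepsilon,K>0$ there is $C<\infty$ with
\[
\P\big(|\Err(\Lambda)|>\Lambda^{1/2+\varepsilon}\big)\le C\Lambda^{-K},\qquad\forall\,\Lambda\ge1 .
\]
\end{thm}

It follows that $\T$ is a spectral invariant.

\begin{thm}\label{zeta}
Almost surely, $\zeta(s):=\sum_{n\ge1}\lambda_n^{-s}$ extends meromorphically to $\{\Re s>1/2\}$. Its only pole there is $s=1$, and
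\[
\zeta(s)=\frac1{\alpha(s-1)}+\T-b+O(s-1).
\]
\end{thm}

Working with complex $\Lambda$, we also reach the counting function.

\begin{thm}\label{Weyl}
There is $\delta_0>0$ such that almost surely, as $\Lambda\to\infty$,
\[
\mathcal N(\Lambda)=\frac\Lambda\alpha+O(\Lambda^{1-\delta_0}),\qquad
\sum_{0<\lambda_n\le\Lambda}\frac1{\lambda_n}=\frac{\ln\Lambda}\alpha+\T-b+O(\Lambda^{-\delta_0}).
\]
\end{thm}

We turn to massive matter. For $\Re s>1$,
\[
\sum_{n\ge1}\big[(\lambda_n+\Lambda)^{-s}-\lambda_n^{-s}\big]=-s\Lambda\zeta(1+s)+\sum_{n\ge1}\lambda_n^{-s}\Big[\Big(1+\frac\Lambda{\lambda_n}\Big)^{-s}-1+\frac{s\Lambda}{\lambda_n}\Big].
\]
By Theorem \ref{zeta}, the right side is holomorphic near $s=0$. Minus its derivative at $0$ is the logarithm of the zeta-regularized ratio of the massive and massless determinants. This ratio is therefore
\begin{equation}\label{Det}
\Det(\Lambda)=\exp\big\{(\T-b)\Lambda-F(\Lambda)\big\}=1+(\T-b)\Lambda+O(\Lambda^2).
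\end{equation}
Giving a mass to a free scalar field thus weights the surface by $\Det(\Lambda)^{-1/2}$.

When $g$ has constant curvature, let $\P^{\mathrm L}$ be the probability measure proportional to $\varrho\,\P$, where
\[
\varrho:=W^{(1+\kappa)(1-\mathbf h)}\ \text{ if }\mathbf h\ge1,\qquad \varrho:=W^{\kappa-2}\mu(U_1)\mu(U_2)\mu(U_3)\ \text{ if }\mathbf h=0,
\]
and $U_1,U_2,U_3$ are disjoint closed discs. Under $\P^{\mathrm L}$, $(\Sigma,\hat\mu)$ is the unit-area surface of Liouville field theory \cite{DKRV,DRV,GRV19}. For $\mathbf h=0$ this holds up to a M\"obius map: by Girsanov's theorem we get a mixture of the measures of \cite{DKRV} with three $\gamma$-insertions, and these are conformally equivalent.

\begin{thm}\label{gravity}
Let $\gamma\in(0,2)$ and $\mathbf h\ge0$. For all $\beta,\Lambda>0$, the variables
\[
\Det(\Lambda)^{-\beta},\qquad e^{-\beta\T},\qquad e^{-\beta\S}
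\]
are integrable under $\P$ and under $\P^{\mathrm L}$. As $\Lambda\downarrow0$, the probability measure proportional to $\Det(\Lambda)^{-\beta/\Lambda}\,\P^{\mathrm L}$ converges in total variation to the one proportional to $e^{-\beta\T}\,\P^{\mathrm L}$.
\end{thm}

\begin{rem}
Let $\mathbf h\ge2$ and $\beta>0$. Integrating over the constant mode shows that the path integral of \cite{LRV}, with cosmological constant $\bar\mu>0$, has total mass proportional to
\[
\E^{\mathrm L}[e^{-\beta\S}]\int_0^\infty y^{(1+\kappa)(\mathbf h-1)-4\beta/\alpha-1}e^{-\bar\mu y}\d y .
\]
So for every $\gamma\in(0,2)$ it is finite exactly when $\beta<\frac{\mathbf h-1}2(\frac4{\gamma^2}-\frac{\gamma^2}4)$.
\end{rem}

\begin{rem}
Theorem \ref{gravity} implies that $D/W$ has all negative exponential moments, which \cite{CHM} proved on the binary tree. Such a bound does not suffice on the sphere. There the unbounded energy $I(\mu)$ enters with a negative sign, and it has to cancel against the entropy term $D/W$. The spectral formula makes this cancellation automatic.
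\end{rem}

\begin{rem}
We expect the exponent $1/2$ in Theorem \ref{main} to be optimal, but we do not prove it. We do not compute $b$ in closed form, and we treat neither $\gamma=2$ nor general insertions.
\end{rem}

We write $f\lesssim g$ for $f\le Cg$. The constants $c,C$ may depend on $(\Sigma,g)$, on $\gamma$ and on fixed exponents such as $p,\theta,K$. They never depend on the variables $t,x,\tau,\phi$ used below.

Section \ref{prelim} sets up the change of measure and the killed Green functions. Section \ref{secmain} proves Theorem \ref{main}, by writing the remainder as the limit of a martingale whose increments only involve one-point functions. Section \ref{secWeyl} proves Theorems \ref{zeta} and \ref{Weyl}, and Section \ref{secgravity} proves Theorem \ref{gravity}. The four lemmas of Section \ref{prelim} are proved in Appendix \ref{App}.

\section{Change of Measure and Killed Green Functions}\label{prelim}

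Let $\D$ be the unit disc and $\D_s:=e^{-s}\D$. Let $L$ be the centred Gaussian field on $\D$ with covariance $\ln\frac1{|z-w|}$, and let $M_L$ be its chaos with parameter $\gamma$, normalized so that its mean is Lebesgue measure.

We use the following standard facts \cite{Kah,Sha,BP}. The measures $\mu$ and $M_L$ do not depend on the regularization and have full support. Their total masses have moments of every order $p\in(-\infty,\kappa)$. For $p\in(0,\kappa)$, both satisfy
\begin{equation}\label{multifractal}
\E\big[\nu(B(x,r))^p\big]\lesssim r^{(2+\gamma^2/2)p-\gamma^2p^2/2},\qquad r\le1 .
\end{equation}
Finally $\mu=\rho_tM^t$, where $M^t$ is the chaos of $X-X_t$. The measure $M^t$ has mean $v$ and is independent of $\F_t$.

Put $K^t:=G-K_t$ and $\mu^{t,x}:=e^{\gamma^2K^t(x,\cdot)}\mu$. For measurable $H\ge0$, Girsanov's theorem gives
\begin{equation}\label{Girsanov}
\E\Big[\int H(x,\mu)\,\mu(\mathrm dx)\,\Big|\,\F_t\Big]=\int\E\big[H(x,\mu^{t,x})\mid\F_t\big]\,\mu_t(\mathrm dx).
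\end{equation}
This replaces the spinal decomposition used in \cite{CRM}. Since $K^t\ge-C$, we have $\mu^{t,x}\ge c\mu$.

\subsection{The measure seen from the root}
The model for $\mu^{t,x}$ near $x$ is $\nu_*:=|z|^{-\gamma^2}M_L$. The field $L(e^{-s}\cdot)$ has the law of $L$ plus an independent centred Gaussian constant of variance $s$. Hence
\begin{equation}\label{scaling}
\text{the pull-back of $\nu_*$ by $z\mapsto e^{-s}z$ has the law of } e^{S_s}\nu_*,
\end{equation}
where $S_s$ is Gaussian with mean $-\alpha s$ and variance $\gamma^2s$, independent of $\nu_*$. Note that $\E[e^{-S_s}]=e^{2s}$.

For a small $\delta>0$, set $Z(\nu):=\sup_{x}\sup_{r\le1}r^{-\delta}\nu(B(x,r))$, and call $\nu$ \emph{regular} if $Z(\nu)<\infty$. The exponent in \eqref{multifractal} exceeds $2$ for $p\in(1,\kappa)$. Summing over nets shows that $Z(\mu)$ and $Z(M_L)$ have a moment of order larger than $1$, if $\delta$ is small.

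Next, choose $p>1$ with $p\gamma^2<2+\gamma^2/2$. Applying \eqref{multifractal} to annuli, with a small exponent, shows that $\int|z|^{-p\gamma^2}\d M_L$ has a moment of positive order. Moreover $\nu_*(B)\le(\int|z|^{-p\gamma^2}\d M_L)^{1/p}M_L(B)^{1-1/p}$. So, after decreasing $\delta$, $Z(\nu_*)$ also has a moment of positive order. We fix such a $\delta$.

For $\tau>0$, define
\[
a=a_\tau(t,x):=\tau e^{-2t}\rho_t(x),\qquad \Gamma_t:=e^{-t}\|\nabla\ln\rho_t\|_\infty,\qquad w_t:=e^{-2t}\|\rho_t\|_\infty/W_t .
\]
The number $a$ is roughly the mass that $\tau\mu_t$ gives to $B(x,e^{-t})$.

\begin{lem}\label{local}
There is $r_0>0$ such that the following holds for all $t\ge0$ and $x\in\Sigma$, with $r:=r_0e^{-t}$. There is a conformal embedding $\Psi:2\D\to B(x,e^{-t})$ with $\Psi(0)=x$, $|\Psi'(0)|=r$ and $d(\Psi z,\Psi w)\asymp r|z-w|$. On an enlarged probability space, for all $\tau>0$,
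\[
\Psi^*(\tau\mu^{t,x})=e^{u_0+\gamma N+E(z)}\nu_*\ \text{ on }\D,\qquad |E(z)|\le A|z|,\qquad A:=C(1+\Gamma_t)+J,
\]
where
\[
u_0:=\ln\tau+\alpha\ln r+\gamma\xi_t(x)=\ln a+O(1).
\]
Here $(X-X_t,\nu_*,N,J)$ is independent of $\F_t$. The variable $N$ is centred Gaussian, has variance in $[1,C]$, and is independent of $\nu_*$. Each exponential moment of $J\ge0$ is bounded uniformly in $t$ and $x$.
\end{lem}

In particular $\mu^{t,x}$ is a.s. regular. Call a nonnegative process $(\Theta_t)$ \emph{tempered} if $\sup_te^{-\eta t}\E[\Theta_t^p]<\infty$ for all $p,\eta>0$. Sums, products, positive powers and conditional expectations preserve this property.

\begin{lem}\label{tempered}
The process $e^{\Gamma_t}$ is tempered, and $\E[(W_t/W)^p\mid\F_t]\lesssim e^{p\Gamma_t}$ for all $p>0$. If $\Theta$ is tempered and $\eta>0$, then $\int_0^\infty\Theta_tw_t^\eta\d t$ has all moments. Moreover, $(D_t)$ is bounded in $L^p$ for $1<p<\kappa$.
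\end{lem}

\subsection{Killed Green functions}
Regular measures belong to the Kato class, so classical potential theory applies to them \cite{BHH,FOT}. For regular $\nu\ne0$ on $\Sigma$, let $G_\nu$ be the Green function of $-\frac1{2\pi}\Delta+\nu$. For regular $\nu$ on $\D$, let $G^s_\nu$ be the Green function of the same operator in $\D_s$, with zero boundary values.

These are the Green functions of Brownian motion killed at rate $\nu$. They are nonnegative, symmetric, conformally invariant and decreasing in $\nu$. The point where the motion started at $x$ is killed has law $G_\nu(x,y)\nu(\mathrm dy)$, and likewise in $\D_s$ before the exit time. Once the logarithmic singularity is removed, the Green functions are continuous. We set
\[
R_\nu(x):=\lim_{y\to x}\big[G_\nu(x,y)+\ln d(x,y)\big],\qquad R^s_\nu:=\lim_{z\to0}\big[G_\nu^s(0,z)+\ln|z|\big].
\]
The resolvent identity gives
\begin{equation}\label{resolvent}
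R^s_{\nu_1}-R^s_{\nu_2}=\int G^s_{\nu_1}(0,z)\,G^s_{\nu_2}(0,z)\,(\nu_2-\nu_1)(\mathrm dz).
\end{equation}
Let $\Pi_\nu(s)$ be the probability that the motion started at $0$ leaves $\D_s$ before it is killed. The Markov property at the exit time gives, with $\Psi$ as in Lemma \ref{local},
\begin{align}
0&\le R^0_\nu-R^s_\nu\le s\,\Pi_\nu(s),\label{exit1}\\
0&\le R_\nu(x)-\ln r-R^s_{\Psi^*\nu}\le\Pi_{\Psi^*\nu}(s)\sup_{y\in\Psi(\partial\D_s)}G_\nu(x,y).\label{exit2}
\end{align}

\begin{lem}\label{apriori}
For regular $\nu\neq0$ on $\Sigma$,
\[
G_\nu\le G+|\nu|^{-1}+C\big(1+\ln_+Z(\hat\nu)\big),\qquad R_\nu\ge-C\big(1+\ln_+Z(\nu)\big).
\]
For regular $\nu$ on $\D$, we have $0\le-R_\nu^s\le s+C(1+\ln_+Z(\nu))$.
\end{lem}

Let $\nu$ be regular with full support in $\Sigma$. Then $G\in L^2(\nu\otimes\nu)$. So the form $\frac1{2\pi}\int|\nabla f|^2\d v$ on $L^2(\nu)$ has discrete spectrum $(\lambda_n(\nu))_{n\ge0}$, with $\sum_{n\ge1}\lambda_n(\nu)^{-2}<\infty$, and continuous orthonormal eigenfunctions $\psi_n$. Define
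\[
\L(\nu):=\ln|\nu|-\sum_{n\ge1}\Big[\frac1{\lambda_n(\nu)}-\ln\Big(1+\frac1{\lambda_n(\nu)}\Big)\Big]+\int m\d\nu-|\nu|I(\nu).
\]
The next lemma says that $\L(\nu)$ behaves like $\ln\det(-\frac1{2\pi}\Delta+\nu)$.

\begin{lem}\label{variation}
For continuous $f$, we have $\frac{\mathrm d}{\mathrm d\varepsilon}\L(e^{\varepsilon f}\nu)\big|_{\varepsilon=0}=\int fR_\nu\d\nu$. Moreover,
\[
\big|\L(\nu)-\ln|\nu|\big|\lesssim1+|\nu|\big(1+\ln_+Z(\nu)+\ln_+Z(\hat\nu)\big).
\]
\end{lem}

\section{Proof of Theorem \ref{main}}\label{secmain}

The constant $b$ is defined in Lemma \ref{Phi} below. For deterministic $\tau>0$, put
\begin{equation}\label{defY}
Y(\tau):=\L(\tau\mu)+\frac\tau\alpha\big(\gamma D+W\ln\tau-W\big)-b\tau W .
\end{equation}
Since $\lambda_n(\tau\mu)=\lambda_n/(\tau W)$, the definition \eqref{defT} of $\T$ gives
\begin{equation}\label{YErr}
Y(\tau)=\ln(\tau W)-\Err(\tau W).
\end{equation}
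We study $Y(\tau)$ through the martingale $Y_t(\tau):=\E[Y(\tau)\mid\F_t]$. A decomposition in the same spirit is used for general branching processes in \cite{IKM}. The increments of $Y_t(\tau)$ are governed by the one-point function
\[
y_\tau(t,x):=\E\big[R_{\tau\mu^{t,x}}(x)\mid\F_t\big]+\frac{\ln\tau+\gamma\xi_t(x)}\alpha-b .
\]
The key estimate says that this function is small wherever the local mass $a$ is large.

\begin{lem}\label{onepoint}
For each $\theta\in(0,1/2)$ there is a tempered process $\Theta$, not depending on $\tau$ or $x$, such that
\[
|y_\tau(t,x)|\le\Theta_t\big(a^{-\theta}+(\tau W_t)^{-1}\big).
\]
\end{lem}

\begin{prop}\label{bracket}
For each $\theta\in(0,1/2)$ there is a random variable $\Xi$, with all moments finite, such that the following holds. For every $\tau>0$, the martingale $Y_t(\tau)$ is continuous, and
\[
\langle Y(\tau)\rangle_\infty\le\Xi\,(1+\tau W)^{2-2\theta},\qquad|\E[Y(\tau)]|\lesssim1+|\ln\tau|+\tau^{1-\theta}.
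\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{bracket}]
We may take $\varepsilon<1$ and $\Lambda$ large. Let $\theta=\frac12-\frac\varepsilon4$. The event
\[
\mathcal A:=\{\Xi\le\Lambda^{\varepsilon/4},\ \Lambda^{-\varepsilon/4}\le W\le\Lambda^K\}
\]
satisfies $\P(\mathcal A^c)\lesssim\Lambda^{-K}$.

Let $\tau$ be a positive multiple of $\Lambda^{-K}$ with $\tau\le2\Lambda^{1+\varepsilon/4}$. Then $|\E[Y(\tau)]|\lesssim\Lambda^{(1+\varepsilon)/2}$. On $\mathcal A\cap\{\tau W\le\Lambda+1\}$, the bracket of $Y(\tau)$ is at most $C\Lambda^{1+3\varepsilon/4}$. The exponential inequality for continuous martingales gives
\[
\P\big(\mathcal A,\ \tau W\le\Lambda+1,\ |Y(\tau)-\E[Y(\tau)]|>\Lambda^{(1+\varepsilon)/2}\big)\le2\exp(-c\Lambda^{\varepsilon/4}).
\]
There are polynomially many such $\tau$, and on $\mathcal A$ consecutive values of $\tau W$ differ by at most $1$. By \eqref{YErr}, outside an event of probability $O(\Lambda^{-K})$ there are $\Lambda_-\in[\Lambda-1,\Lambda]$ and $\Lambda_+\in[\Lambda,\Lambda+1]$ with $|\Err(\Lambda_\pm)|\lesssim\Lambda^{(1+\varepsilon)/2}$.

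The function $F$ is convex and $F(0)=0$, so $F(\Lambda)/\Lambda$ is nondecreasing. Therefore
\begin{equation}\label{interp}
\frac{\Err(\Lambda_-)}{\Lambda_-}-\frac C\Lambda\le\frac{\Err(\Lambda)}\Lambda\le\frac{\Err(\Lambda_+)}{\Lambda_+}+\frac C\Lambda ,
\end{equation}
and the theorem follows.
\end{proof}

\subsection{The martingale: proof of Proposition \ref{bracket} assuming Lemma \ref{onepoint}}
By Lemma \ref{apriori}, $\|R_{\tau\mu}\|_\infty$ has all moments. By Lemma \ref{variation}, $\L(\tau\mu)\in L^p$ for $p<\kappa$. The bounds in these lemmas change only by constants when $\mu$ is multiplied by a function bounded above and below. This justifies the differentiations under the expectation that follow.

By the martingale representation theorem, $\E[\L(\tau\mu)\mid\F_t]=\E[\L(\tau\mu)]+\sum_j\int_0^t\varphi_j\d B^j$ for some integrands $\varphi_j$. We identify them by the usual Clark--Ocone argument. Adding a drift $\varepsilon$ to $B^j$ on $(t_1,t_2]$ multiplies $\mu$ by $\exp(\gamma\varepsilon e_j\int_{t_1}^{t_2}\sqrt{q_j})$. Let $\chi$ be bounded and $\F_{t_1}$-measurable. The Cameron--Martin formula and Lemma \ref{variation} give
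\[
\E\Big[\chi\int_{t_1}^{t_2}\varphi_j\d t\Big]=\E\big[\chi\,\L(\tau\mu)(B^j_{t_2}-B^j_{t_1})\big]
=\gamma\tau\int_{t_1}^{t_2}\sqrt{q_j(t)}\;\E\Big[\chi\int e_jR_{\tau\mu}\d\mu\Big]\d t .
\]
By \eqref{Girsanov}, it follows that
\[
\varphi_j(t)=\gamma\tau\sqrt{q_j(t)}\int e_j(x)\,\E\big[R_{\tau\mu^{t,x}}(x)\mid\F_t\big]\,\mu_t(\mathrm dx).
\]
By It\^o's formula, the integrands of $W_t$ and $D_t$ are $\gamma\sqrt{q_j}\int e_j\d\mu_t$ and $\sqrt{q_j}\int e_j(1+\gamma\xi_t)\d\mu_t$. Inserting the three integrands in \eqref{defY} yields
\[
\mathrm dY_t(\tau)=\gamma\tau\sum_j\sqrt{q_j(t)}\Big(\int e_j\,y_\tau(t,\cdot)\d\mu_t\Big)\mathrm dB^j_t .
\]

Since $|T'|=2T(1+T)$, we have $\sup_jq_j(t)\lesssim e^{-2t}$. We apply Bessel's inequality, then Lemma \ref{onepoint} and the bound $a\le\tau W_tw_t$:
\[
\frac{\mathrm d\langle Y(\tau)\rangle_t}{\mathrm dt}\lesssim\tau^2e^{-2t}\int y_\tau^2\rho_t^2\d v=\tau\int a\,y_\tau^2\d\mu_t
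\lesssim\Theta_t^2\big[(\tau W_t)^{2-2\theta}w_t^{1-2\theta}+w_t\big].
\]
So the bound on the bracket holds with
\[
\Xi:=C\int_0^\infty\Theta_t^2\big[(W_t/W)^{2-2\theta}w_t^{1-2\theta}+w_t\big]\d t .
\]
This variable has all moments by Lemma \ref{tempered}.

For $\tau\le1$, the bound on the mean follows from Lemma \ref{variation}. For $\tau\ge1$, use Lemma \ref{variation} with $f=1$, and then \eqref{Girsanov} and Lemma \ref{onepoint} at $t=0$. They give
\[
\frac{\mathrm d}{\mathrm d\tau}\E[Y(\tau)]=\int y_\tau(0,x)\,\mu_0(\mathrm dx)=O(\tau^{-\theta}).
\]
Integrating in $\tau$ completes the proof.\qed

\subsection{The one-point function: proof of Lemma \ref{onepoint}}
We first treat the model measure $\nu_*$. The use of scaling around a typical point to obtain the Weyl constant goes back to \cite{BW}. We begin by showing that heavy killing confines the motion.

\begin{lem}\label{survival}
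For each $K>0$ there is $\eta>0$ such that
\[
\P\big(\Pi_{e^u\nu_*}(0)>\exp(-e^{\eta u})\big)\lesssim e^{-Ku},\qquad u\ge0 .
\]
Consequently $\Pi_*:=\sup_{u\in\mathbb R}e^u\,\Pi_{e^u\nu_*}(0)$ has all moments, and for $\theta\in(0,1]$,
\begin{equation}\label{meanPi}
\E\big[\Pi_{e^u\nu_*}(s)\big]\lesssim e^{-\theta u+2\theta s},\qquad u\in\mathbb R,\ s\ge0 .
\end{equation}
\end{lem}

\begin{proof}
Let $u$ be large and $\varepsilon:=e^{-2\eta u}$. Consider the event that $Z(M_L)\le e^{Ku}$ and that $M_L(B(z,\varepsilon))\ge e^{-u}$ for all $|z|\le1/2$. Each of these balls contains one of $O(\varepsilon^{-2})$ fixed balls of radius $\varepsilon/2$. By scaling and the negative moment of order $2K$, the event fails with probability $\lesssim e^{-Ku}+\varepsilon^{-C}e^{-2Ku}$, where $C$ does not depend on $\eta$. This is $\lesssim e^{-Ku}$ if $\eta$ is small.

Work on this event and fix $|z|\le1/2$. Let $\sigma$ be the restriction of $M_L$ to $B(z,\varepsilon)$, normalized to a probability measure. Then $\sigma\le e^u\nu_*$ and $Z(\sigma)\le e^{(K+1)u}$. Let $G^B$ be the ordinary Green function of $B:=B(z,2\varepsilon)$. We have
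\[
\sup G^B\sigma\le\int_0^1\min\big(1,Z(\sigma)y^\delta\big)\frac{\mathrm dy}y\le C_1u,\qquad G^B\sigma(z)\ge\ln2 .
\]
Put $\sigma':=\sigma/(2C_1u)$, so that $G^B\sigma'\le1/2$. Let $h(y)$ be the probability that the motion from $y$, killed at rate $\sigma'$, leaves $B$ alive. Then $1-h=G^B(h\sigma')$. Thus $h\ge1/2$, and therefore $1-h(z)\ge c/u$.

To leave $\D$, the motion must exit at least $\lfloor1/(4\varepsilon)\rfloor$ such balls in succession. Hence $\Pi_{e^u\nu_*}(0)\le\exp(-ce^{2\eta u}/u)$, which proves the first claim.

For $p\ge1$, monotonicity gives $\Pi_*^p\le1+\sum_{n\ge0}e^{p(n+1)}\Pi_{e^n\nu_*}(0)$, and the right side is integrable. Finally, $\Pi_{e^u\nu_*}(0)\le(\Pi_*e^{-u})^\theta$ and $\E[e^{-\theta S_s}]\le e^{2\theta s}$. So \eqref{meanPi} follows from \eqref{scaling}.
\end{proof}

\begin{lem}\label{Phi}
Let $\Phi(u):=\E[R^0_{e^u\nu_*}]+u/\alpha$. The limit $b:=\lim_{u\to\infty}\Phi(u)$ exists. For each $\theta\in(0,1]$, we have $|\Phi(u)-b|\lesssim e^{-\theta u}$ on $\mathbb R$.
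\end{lem}

\begin{proof}
Lemma \ref{apriori} gives $|\Phi(u)|\lesssim1+|u|$. By \eqref{scaling} and $\E[S_s]=-\alpha s$,
\begin{equation}\label{Phiscale}
\E\big[R^s_{e^u\nu_*}\big]+u/\alpha=\E[\Phi(u+S_s)].
\end{equation}
So \eqref{exit1} and \eqref{meanPi} imply
\[
0\le\Phi(u)-\E[\Phi(u+S_s)]\le Cse^{2s-u}.
\]
Divide by $s$ and let $s\downarrow0$ in the sense of distributions. We find that $f:=\alpha\Phi'-\frac{\gamma^2}2\Phi''$ is a function with $0\le f(u)\le Ce^{-u}$. Since $2\alpha/\gamma^2=\kappa-1$, solving this equation gives
\[
\Phi'(u)=\frac2{\gamma^2}\int_u^\infty e^{-(\kappa-1)(u'-u)}f(u')\d u'+c_0e^{(\kappa-1)u}
\]
for some real $c_0$. The linear growth of $\Phi$ forces $c_0=0$, so $0\le\Phi'(u)\lesssim e^{-u}$. This proves the claim for $u\ge0$. For $u<0$, the linear bound suffices.
\end{proof}

\begin{proof}[Proof of Lemma \ref{onepoint}]
We use Lemma \ref{local} and write $\E_t$ for $\E[\,\cdot\mid\F_t]$. Put
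\[
\nu:=\tau\mu^{t,x},\qquad \nu_1:=\Psi^*\nu,\qquad \nu_2:=e^{u_0+\gamma N}\nu_* ,
\]
so that $\nu_1=e^E\nu_2$. Since $N$ is centred and independent of $\nu_*$, the definition of $u_0$ gives
\begin{equation}\label{three}
y_\tau(t,x)=\E_t\big[R_\nu(x)-\ln r-R^0_{\nu_1}\big]+\E_t\big[R^0_{\nu_1}-R^0_{\nu_2}\big]+\E_t\big[\Phi(u_0+\gamma N)-b\big].
\end{equation}
The last term is $O(a^{-\theta})$ by Lemma \ref{Phi}.

For the first term, recall that $\nu\ge c\tau\mu$. Lemma \ref{apriori} then gives, on $\Psi(\partial\D)$,
\[
G_\nu(x,\cdot)\lesssim1+t+\ln_+Z(\hat\mu)+(\tau W)^{-1}.
\]
Also $\Pi_{\nu_1}(0)\le\min\{1,(\Pi_*e^{A-u_0-\gamma N})^\theta\}$. By \eqref{exit2}, H\"older's inequality and Lemma \ref{tempered}, the first term is at most
\[
Ce^{C\Gamma_t}\Big(1+t+\E_t\big[\ln_+^2Z(\hat\mu)\big]^{1/2}\Big)a^{-\theta}+Ce^{\Gamma_t}(\tau W_t)^{-1}.
\]

For the second term, we use \eqref{resolvent} with $G^0_{\nu_1}(0,z)\le\ln\frac1{|z|}$ and $|e^{E(z)}-1|\le e^A|z|$. The killing law $G^0_{\nu_2}(0,z)\nu_2(\mathrm dz)$ gives mass at most $\Pi_{\nu_2}(n)$ to $\D_{n-1}\setminus\D_n$. Hence
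\[
|R^0_{\nu_1}-R^0_{\nu_2}|\le e^A\sum_{n\ge1}ne^{1-n}\,\Pi_{\nu_2}(n).
\]
Since $\Pi\le1$ and $2\theta<1$, H\"older's inequality and \eqref{meanPi} with exponent $1/2$ give
\[
\E_t\big[e^A\,\Pi_{\nu_2}(n)\big]\lesssim e^{C\Gamma_t}\,\E_t[\Pi_{\nu_2}(n)]^{2\theta}\lesssim e^{C\Gamma_t}a^{-\theta}e^{2\theta n}.
\]
The series converges, so the second term is $O(e^{C\Gamma_t}a^{-\theta})$. All the prefactors obtained are tempered.
\end{proof}

\section{Proofs of Theorems \ref{zeta} and \ref{Weyl}}\label{secWeyl}

\subsection{The zeta function: proof of Theorem \ref{zeta}}
Apply Theorem \ref{main} and the Borel--Cantelli lemma along the integers, and interpolate with \eqref{interp}. Almost surely, $\Err(\Lambda)=O(\Lambda^{1/2+\varepsilon})$ at infinity for every $\varepsilon>0$. Near zero, $F(\Lambda)=O(\Lambda^2)$. For real $s\in(1,2)$, termwise integration therefore gives
\[
-\frac{\pi\,\zeta(s)}{s\sin\pi s}=\int_0^\infty\frac{F(\Lambda)}{\Lambda^{s+1}}\d\Lambda=\frac1{\alpha(s-1)^2}+\frac{\T-b-1/\alpha}{s-1}+h(s),
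\]
where $h$ is holomorphic in $\{1/2<\Re s<2\}$. In particular $\zeta$ converges for $\Re s>1$. It remains to multiply by the entire function $-s\sin(\pi s)/\pi=(s-1)+(s-1)^2+O((s-1)^3)$.\qed

\subsection{Complex mass: proof of Theorem \ref{Weyl}}
For $\phi\in(0,1/4)$, put
\[
\omega_\phi:=e^{i(\pi-\phi)},\qquad\Omega_\phi:=\{\omega:\tfrac12\le|\omega|\le2,\ 0\le\arg\omega\le\pi-\phi/2\}.
\]
Let $\nu$ be regular with full support in $\Sigma$. Summing over all eigenvalues, we have for $\omega>0$
\[
G_{\omega\nu}(x,\cdot)=\sum_n\frac{\psi_n(x)\psi_n}{\lambda_n(\nu)+\omega},\qquad
R_{\omega\nu}(x)-R_\nu(x)=\sum_n\frac{(1-\omega)\psi_n(x)^2}{(\lambda_n(\nu)+\omega)(\lambda_n(\nu)+1)} .
\]
The first formula holds in $L^2(\nu)$, and the second follows from Mercer's theorem. They define holomorphic extensions to $\omega\in\mathbb C\setminus(-\infty,0]$. On $\Omega_\phi$ we have $|\lambda+\omega|\ge c\phi(\lambda+1)$ for $\lambda\ge0$, and thus
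\begin{equation}\label{sector}
\phi|R_{\omega\nu}(x)-R_\nu(x)|+\phi^2\int|G_{\omega\nu}(x,\cdot)|^2\d\nu\lesssim\sum_n\frac{\psi_n(x)^2}{(\lambda_n(\nu)+1)^2}\le2\big(R_{\nu/2}(x)-R_\nu(x)\big).
\end{equation}
The same holds in $\D_s$ with the Dirichlet eigenvalues, and \eqref{resolvent} extends to $\omega\nu_1,\omega\nu_2$ by analytic continuation.

The functions $F$, $\Err$, $Y$ and $y_\tau$ extend to the slit plane as well, with the principal logarithm. From $x-\ln(1+x)=\int_0^xy(1+y)^{-1}\d y$ we get $|F(\omega_\phi\Lambda)|\lesssim\phi^{-1}F(\Lambda)$.

\begin{lem}\label{complex}
There are $\theta_0\in(0,1/2)$ and a tempered process $\Theta$, not depending on $\tau,x,\phi$, such that, with $a=a_\tau(t,x)$,
\[
|y_{\omega_\phi\tau}(t,x)|\le\phi^{-2}\Theta_t\big(a^{-\theta_0}+(\tau W_t)^{-1}\big).
\]
\end{lem}

\begin{proof}
Keep the notation of \eqref{three}. Put $s:=\frac1{16}\ln_+a$ and
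\[
H:=1+t+\ln_+a+|N|+A+\ln_+Z(\nu_*)+\ln_+Z(\hat\mu)+(\tau W)^{-1}.
\]
Then $\E_t[H^2]^{1/2}\le\Theta_t(1+\ln_+a+(\tau W_t)^{-1})$ for a tempered $\Theta$. For $\omega\in[\frac12,2]$, Lemma \ref{apriori} and \eqref{exit2} show that
\[
|R_{\omega\nu}(x)|+|R^s_{\omega\nu_1}|+|R^s_{\omega\nu_2}|+\sup_{\Psi(\partial\D_s)}G_{\omega\nu}(x,\cdot)\lesssim H .
\]
By \eqref{sector}, $|y_{\omega_\phi\tau}-y_\tau|\lesssim\phi^{-1}\E_t[H]$. So for $a\le1$ the claim follows from Lemma \ref{onepoint}. Let $a>1$. We split as in \eqref{three}, but in the smaller disc $\D_s$.

\emph{First term.} The function $f(\omega):=R_{\omega\nu}(x)-\ln r-R^s_{\omega\nu_1}$ is holomorphic. By \eqref{sector}, $|f|\lesssim H/\phi$ on $\Omega_\phi$. By \eqref{exit2}, $|f|\lesssim H\Pi$ on $[\frac12,2]$, where $\Pi:=\Pi_{\nu_1/2}(s)$. In logarithmic coordinates $\Omega_\phi$ is a rectangle, and the side $[\frac12,2]$ has harmonic measure at least $c\phi$ from $\omega_\phi$. The two-constants theorem gives
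\[
|f(\omega_\phi)|\lesssim\phi^{-1}H\,\Pi^{c\phi}.
\]
By Markov's inequality, $\nu_1/2\ge\sqrt a\,\nu_*$ outside an event of conditional probability $\lesssim e^{C\Gamma_t}a^{-1/2}$. Also $\P(e^{S_s}<a^{-1/4})\le e^{2s}a^{-1/4}=a^{-1/8}$. Now use \eqref{scaling}, and Lemma \ref{survival} with $K=1$ and $u=\frac14\ln a$. We obtain
\[
\E_t[\Pi^{2c\phi}]\lesssim e^{C\Gamma_t}a^{-1/8}+\exp(-2c\phi a^{\eta/4})\lesssim e^{C\Gamma_t}a^{-1/8}+\phi^{-1}a^{-\eta/4}.
\]

\emph{Second term.} On $\D_s$ we have $|e^E-1|\le e^{A-s}$. By \eqref{resolvent}, the Cauchy--Schwarz inequality and \eqref{sector},
\[
|R^s_{\omega_\phi\nu_1}-R^s_{\omega_\phi\nu_2}|\lesssim e^{2A}a^{-1/16}\phi^{-2}H .
\]

\emph{Third term.} By \eqref{sector} and Lemma \ref{apriori}, $\Phi$ is holomorphic in $\{|\Im u|<\pi\}$, with linear growth on closed substrips. By \eqref{Phiscale}, the third term equals $\E_t[\Phi(U+i(\pi-\phi))-b]$, where $U:=u_0+\gamma N+S_s$. Given $\F_t$, the variable $U$ is Gaussian with variance at least $\gamma^2$. Shifting the contour back to the real line multiplies its density by a factor of modulus at most $e^{\pi^2/(2\gamma^2)}$. So the third term is
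\[
\lesssim\E_t|\Phi(U)-b|\lesssim\E_t[e^{-U}]\lesssim a^{-1}e^{2s}=a^{-7/8}.
\]

Applying the Cauchy--Schwarz inequality under $\E_t$ to the first two terms proves the lemma for any $\theta_0<\min(1/16,\eta/8)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Weyl}]
The proof of Proposition \ref{bracket} applies to the real and imaginary parts of $Y(\omega_\phi\tau)$. Indeed, the first variation is given by \eqref{complexvar}, integrability follows from \eqref{sector} and the bound on $F(\omega_\phi\Lambda)$, and Lemma \ref{complex} replaces Lemma \ref{onepoint}. For $\tau\ge1$, the means are $O(\phi^{-2}\tau^{1-\theta_0})$. The brackets are at most $\phi^{-4}\Xi(1+\tau W)^{2-2\theta_0}$, where $\Xi$ does not depend on $\phi$ or $\tau$.

Let $\tau$ run over the large integers, and put $\phi:=\tau^{-\theta_0/8}$ and $\Lambda:=\tau W$. The exponential inequality and the Borel--Cantelli lemma, applied on each event $\{\Xi+W\le k\}$, give $Y(\omega_\phi\tau)=O(\tau^{1-\theta_0/2})$ a.s. Taking imaginary parts in \eqref{YErr}, we get
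\[
\sum_{n\ge1}h\Big(\frac\Lambda{\lambda_n}\Big)=\frac{\pi\Lambda}\alpha+O(\phi\Lambda\ln\Lambda),\qquad h(x):=\arg(1+\omega_\phi x)-x\sin\phi .
\]

The function $h$ is close to a step. Since $h'(x)=\sin\phi\,(|1+\omega_\phi x|^{-2}-1)$, we have $|h(x)|\lesssim\sqrt\phi\,x^2$ for $x\le1-\sqrt\phi$. Since $\arg(1+\omega_\phi x)=\pi-\phi-\arg(1+\omega_\phi/x)$, we have $|h(x)-\pi|\lesssim\sqrt\phi\,x$ for $x\ge1+\sqrt\phi$. In between, $-2\phi\le h\le\pi$.

As $\min(x,x^2)\asymp x-\ln(1+x)$, these errors add up to $O(\sqrt\phi\,F(\Lambda))=O(\sqrt\phi\,\Lambda\ln\Lambda)$. Hence
\[
\mathcal N\Big(\frac\Lambda{1+\sqrt\phi}\Big)-O(\sqrt\phi\,\Lambda\ln\Lambda)\le\frac\Lambda\alpha\le\mathcal N\Big(\frac\Lambda{1-\sqrt\phi}\Big)+O(\sqrt\phi\,\Lambda\ln\Lambda).
\]
Since $\mathcal N$ is monotone, the Weyl law follows for any $\delta_0<\theta_0/16$.

Summation by parts now gives $\sum_{0<\lambda_n\le\Lambda}\lambda_n^{-1}=\alpha^{-1}\ln\Lambda+c_*+O(\Lambda^{-\delta_0})$ for some random $c_*$. A second summation by parts gives $\zeta(1+\varepsilon)=(\alpha\varepsilon)^{-1}+c_*+o(1)$. By Theorem \ref{zeta}, $c_*=\T-b$.
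\end{proof}

\section{Proof of Theorem \ref{gravity}}\label{secgravity}

By \eqref{Det}, the function $\Lambda\mapsto\Lambda^{-1}\ln\Det(\Lambda)=\T-b-F(\Lambda)/\Lambda$ is nonincreasing, and it tends to $\T-b$ at zero. So for $\Lambda'\ge\Lambda$,
\[
\T-b\ge\frac{\ln\Det(\Lambda)}\Lambda\ge\frac{\ln\Det(\Lambda')}{\Lambda'}=\frac{1-\ln\Lambda'}\alpha-\frac{\Err(\Lambda')}{\Lambda'}.
\]
Take $\Lambda'=e^{\alpha(y-1)}$ with $y$ large. For every $K$, Theorem \ref{main} gives
\[
\P\big(\Lambda^{-1}\ln\Det(\Lambda)<-y\big)\le\P\big(\Err(\Lambda')>\Lambda'\big)\lesssim e^{-K\alpha y}.
\]
Hence $\Det(\Lambda)^{-1}$ and $e^{-\T}$ have all moments under $\P$. So does $e^{-\S}$, because $\S\ge4\T-C$ by \eqref{ST}.

To pass to $\P^{\mathrm L}$ by H\"older's inequality, we need $\varrho\in L^{1+\eta}(\P)$ for some $\eta>0$. This is clear for $\mathbf h\ge1$. Let $\mathbf h=0$, and choose $\eta$ so that $p:=\kappa-2+(\kappa+1)\eta<\kappa-1$. Since $\varrho\le W^{\kappa+1}$, three applications of Girsanov's theorem give
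\[
\E[\varrho^{1+\eta}]\le\E\Big[W^p\prod_i\mu(U_i)\Big]\lesssim\int_{U_1\times U_2\times U_3}\E\Big[\big|e^{\gamma^2\sum_iG(x_i,\cdot)}\mu\big|^p\Big]\d v^{\otimes3}.
\]
The discs are at positive distance from each other, so the mass in the last expectation lies between $cW$ and $C\sum_i|\mu^{0,x_i}|$. If $p\le0$, the lower bound shows that the integral is finite. If $p>0$, we use the upper bound and \eqref{Girsanov}, which gives $\int\E[|\mu^{0,x}|^p]\,\mu_0(\mathrm dx)=\E[W^{1+p}]<\infty$.

Finally, as $\Lambda\downarrow0$, the integrable variables $\Det(\Lambda)^{-\beta/\Lambda}$ decrease to $e^{-\beta(\T-b)}$. They converge in $L^1(\P^{\mathrm L})$, which gives convergence in total variation after normalization.\qed

\appendix
\section{Proofs of the Lemmas in Section \ref{prelim}}\label{App}

For $u\le1$, the heat kernel satisfies $p_u(x,x)=(4\pi u)^{-1}+O(1)$ and $|\nabla^kp_u|\lesssim u^{-1-k/2}$. As $u\to\infty$, it converges exponentially fast to $1/v(\Sigma)$, with all derivatives. Consequently,
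\begin{equation}\label{heat}
V_t=t+O(1),\qquad|\nabla^kK_t|\lesssim e^{kt}\quad(k\ge1).
\end{equation}

\begin{proof}[Proof of Lemma \ref{local}]
Fix a finite atlas of isothermal charts. In each of them $G(z,w)+\ln|z-w|$ is smooth, by elliptic regularity. Let $\Psi$ be one of these charts composed with a translation and a dilation. By \eqref{heat},
\[
K^t(\Psi z,\Psi w)=\ln\frac1{|z-w|}+k(z,w),
\]
where each $C^n$ norm of $k$ on $(2\D)^2$ is bounded uniformly in $t$ and $x$. Moreover $\sigma^2:=k(0,0)=-\ln r-V_t(x)$ lies in $[1,C]$ if $r_0$ is small.

We adapt the decomposition of \cite{JSW}, so that the error vanishes at the origin. Put
\[
k_0(z,w):=k(z,w)-\sigma^{-2}k(z,0)k(w,0).
\]
This kernel is zero if $z=0$ or $w=0$. After a smooth cutoff outside $\D^2$, expand it in a real trigonometric basis as $\sum c_{ij}f_i(z)f_j(w)$. The coefficients are symmetric and decay rapidly, uniformly in $t$ and $x$. Replacing each $f_i$ by $f_i-f_i(0)$ does not change the sum on $\D^2$. By polarization, $k_0$ is then the difference of the covariances of two Gaussian series $E_+$ and $E_-$. They vanish at $0$, and their $C^1$ norms have uniform Gaussian tails.

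Let $N$ be centred Gaussian with variance $\sigma^2$. Comparing covariances on $\D$, we get
\[
(X-X_t)\circ\Psi+E_-\ \overset{\rm law}=\ L+\sigma^{-2}k(\cdot,0)N+E_+ ,
\]
with independent summands on each side. Couple the two sides so that they are equal, independently of $\F_t$. Then $(X-X_t)\circ\Psi=L+N+E_0$, where $E_0(0)=0$ and $J:=\gamma\|\nabla E_0\|_\infty$ has uniform Gaussian tails.

Regularizing both fields by convolution shows that $\Psi^*(\tau\mu^{t,x})$ has density
\[
\tau\,\rho_t(\Psi z)\,|\Psi'(z)|^2\exp\Big\{\gamma^2k(0,z)+\gamma N+\gamma E_0(z)-\frac{\gamma^2}2k(z,z)\Big\}
\]
with respect to $\nu_*$. The logarithm of this density is Lipschitz with constant $A$. Its value at $z=0$ is $\ln(\tau r^2\rho_t(x))+\gamma^2\sigma^2/2+\gamma N=u_0+\gamma N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tempered}]
By \eqref{heat}, the field $e^{-t}\nabla X_t$ has bounded variance, and its increments over a distance $y$ have standard deviation $\lesssim e^ty$. Dudley's bound and Gaussian concentration give $\E[e^{p\Gamma_t}]\lesssim e^{C\sqrt t}$. In the same way, $\E[\|\xi_t\|_\infty^p]\lesssim(1+t)^p$.

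By the definition of $\Gamma_t$,
\begin{equation}\label{ball}
ce^{-\Gamma_t}\le\frac{\mu_t(B(x,e^{-t}))}{e^{-2t}\rho_t(x)}\le Ce^{\Gamma_t}.
\end{equation}
Put $Q_x:=e^{2t}M^t(B(x,e^{-t}))$. By \eqref{ball} and Fubini's theorem, $W=\int\rho_t\d M^t\ge ce^{-\Gamma_t}\int Q_x\,\mu_t(\mathrm dx)$. The coupling above gives $Q_x\ge ce^{\gamma N-J}M_L(\D)$, so the negative moments of $Q_x$ are uniformly bounded. Jensen's inequality for $\hat\mu_t$ then yields $\E[(W_t/W)^p\mid\F_t]\lesssim e^{p\Gamma_t}$.

Since $\mu_t=\E[\mu\mid\F_t]$, the bound \eqref{ball} also gives $w_t\lesssim e^{\Gamma_t}w'_t$, where
\[
w'_t:=\min\big\{1,\ e^{-\delta t}\,\E[Z(\mu)\mid\F_t]/W_t\big\}.
\]
By the inequalities of H\"older and Jensen, $\E[w'_t]\lesssim e^{-\delta t}$. As $w_t'\le1$, each of its positive moments decays exponentially in $t$. So $\|\Theta_tw_t^\eta\|_{L^p}$ decays exponentially for each $p$, and Minkowski's inequality gives the claim about $\int\Theta_tw_t^\eta\d t$.

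Finally, It\^o's formula and Bessel's inequality give
\[
\langle D\rangle_\infty\lesssim\sup_tW_t^2\int_0^\infty(1+\|\xi_t\|_\infty)^2w_t\d t .
\]
The inequalities of Burkholder--Davis--Gundy, H\"older and Doob show that $(D_t)$ is bounded in $L^p$ for $1<p<\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{apriori}]
The killing law $\sigma_x:=G_\nu(x,\cdot)\nu$ is a probability measure, and $-\frac1{2\pi}\Delta G_\nu(x,\cdot)=\delta_x-\sigma_x$. Hence $G_\nu(x,\cdot)=c_x+G(x,\cdot)-G\sigma_x$ for a constant $c_x$. Integrating against $\hat\nu$ gives
\[
c_x=|\nu|^{-1}-G\hat\nu(x)+\int G\hat\nu\d\sigma_x .
\]
The upper bound on $G_\nu$ follows from $G\ge-C$ and
\begin{equation}\label{potential}
\sup G\hat\nu\le C+\int_0^1\min\big(1,Z(\hat\nu)y^\delta\big)\frac{\mathrm dy}y\lesssim1+\ln_+Z(\hat\nu).
\end{equation}
In the disc, \eqref{resolvent} with one measure equal to zero gives, for $s'\ge s$,
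\[
-s\ge R^s_\nu\ge R^{s'}_\nu\ge-s'-\int_{\D_{s'}}\ln^2\frac{e^{-s'}}{|z|}\,\nu(\mathrm dz)\ge-s'-CZ(\nu)e^{-\delta s'}.
\]
Take $s'=s+\delta^{-1}\ln_+Z(\nu)$. The lower bound on $\Sigma$ follows from this and from \eqref{exit2}, applied with $t=s=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{variation}]
In this proof, $\lambda_n$ stands for $\lambda_n(\nu)$. The kernel $\sum_{n\ge1}\psi_n\otimes\psi_n/\lambda_n$ equals $G(x,y)-G\hat\nu(x)-G\hat\nu(y)+I(\nu)$. Its difference from $G_\nu-|\nu|^{-1}$ is continuous and nonnegative definite. By Mercer's theorem,
\begin{equation}\label{Mercer}
R_\nu(x)=|\nu|^{-1}+m(x)-2G\hat\nu(x)+I(\nu)-\sum_{n\ge1}\frac{\psi_n(x)^2}{\lambda_n(1+\lambda_n)} .
\end{equation}

Let $\nu_\varepsilon:=e^{\varepsilon f}\nu$. The numbers $1/\lambda_n(\nu_\varepsilon)$, $n\ge1$, are the eigenvalues of the quadratic form
\[
h\longmapsto\int h^2\d\nu_\varepsilon-|\nu_\varepsilon|^{-1}\Big(\int h\d\nu_\varepsilon\Big)^2
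\]
relative to the Dirichlet energy. Both forms ignore constants, so we may impose $\int h\d\nu=0$. The subtracted term is then $O(\varepsilon^2)$. In the basis $(\lambda_n^{-1/2}\psi_n)_{n\ge1}$, the form has matrix
\[
\mathsf A_\varepsilon=\mathsf A^{1/2}\big(1+\varepsilon\mathsf f+O(\varepsilon^2)\big)\mathsf A^{1/2},\qquad\mathsf A:=\mathrm{diag}(\lambda_n^{-1}),\quad\mathsf f_{nk}:=\int f\psi_n\psi_k\d\nu ,
\]
with the error in operator norm. So $\mathsf A_\varepsilon$ is differentiable at $0$ in Hilbert--Schmidt norm.

The series in the definition of $\L$, with its minus sign, is the logarithm of the Carleman determinant $\det_2(1+\mathsf A_\varepsilon)$. Its derivative at $0$ is
\[
-\mathrm{Tr}\big[\mathsf A(1+\mathsf A)^{-1}\mathsf A^{1/2}\,\mathsf f\,\mathsf A^{1/2}\big]=-\sum_{n\ge1}\frac{\int f\psi_n^2\d\nu}{\lambda_n(1+\lambda_n)}.
\]
The other three terms of $\L$ have derivative $\int f\,(|\nu|^{-1}+m-2G\hat\nu+I(\nu))\d\nu$. By \eqref{Mercer}, the total is $\int fR_\nu\d\nu$. The same computation with $\det_2(1+\omega\mathsf A_\varepsilon)$ gives
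\begin{equation}\label{complexvar}
\frac{\mathrm d}{\mathrm d\varepsilon}\L(\omega e^{\varepsilon f}\nu)\Big|_{\varepsilon=0}=\omega\int fR_{\omega\nu}\d\nu,\qquad\omega\in\mathbb C\setminus(-\infty,0].
\end{equation}

For the last claim, note that $0\le x-\ln(1+x)\le x^2/(1+x)$. So the series in $\L(\nu)$ lies between $0$ and
\[
\sum_{n\ge1}\frac1{\lambda_n(1+\lambda_n)}=1+\int m\d\nu-|\nu|I(\nu)-\int R_\nu\d\nu ,
\]
where we used \eqref{Mercer} again. We conclude with Lemma \ref{apriori} and \eqref{potential}.
\end{proof}

\end{document}
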